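# The semialgebraic Whitney extension problem in all dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** If a semialgebraic function on a subset of $\mathbb R^n$ has a $C^m$ extension to $\mathbb R^n$, then it has a semialgebraic $C^m$ extension. We prove this for all $m$ and $n$, answering a question of Bierstone and Milman. We prove the same for systems of linear equations, answering a question of Fefferman and Kollár, and for linear inequalities and closed convex constraints. The results hold in every o-minimal expansion of the real field. They also hold for $C^{m,\omega}$, with norms controlled by a constant that depends only on $m$ and the dimensions. The main tool is a Sard-type theorem with uniform estimates for definable families of functions.

## 1. Introduction

Fix an o-minimal expansion of the real field, for example the semialgebraic sets. "Definable" refers to this structure, with parameters.

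Fefferman [F3] characterized the functions $f:X\to\mathbb R$, with $X\subset\mathbb R^n$ compact, that extend to $C^m$ functions. Bierstone and Milman asked whether a semialgebraic $f$ that has a $C^m$ extension has a semialgebraic one. Fefferman and Kollár [FK] asked the same question for solutions $F$ of a semialgebraic system $A(x)F(x)=b(x)$. See [BCM, Problems 1.1 and 1.2] for both questions.

### Previous results

- Kurdyka and Pawłucki [KP] proved the definable extension theorem when the whole $m$-jet is prescribed on a closed set.
- Aschenbrenner and Thamrongthanyalak [AT] solved the extension problem for $m=1$ and the problem on equations for $m=0$. The latter was solved for polynomial data in [FK].
- Fefferman and Luli [FL] solved both problems for $n=2$.
- Bierstone, Campesato and Milman [BCM] solved both for all $n$ with a loss of derivatives: a $C^{r(m)}$ solution yields a semialgebraic $C^m$ solution.
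- Parusiński and Rainer [PR] solved the extension problem for $C^{1,\omega}$ and the problem on equations for $C^{0,\omega}$. They conjectured that the definable and ordinary $C^{1,\omega}$ trace norms are equivalent, with a constant depending only on $n$.
- In October 2026, Bierstone and Campesato [BC] solved both problems for $\dim X=1$, leaving general $X$ open. Jiang and Luli [JL] treated inequalities $AF\le b$ for $n=1$ and Nash $b$.

### New results

Fix $m\ge0$ and $n,D\ge1$. Let $\mathcal P$ be the space of polynomial maps $\mathbb R^n\to\mathbb R^D$ of degree at most $m$, and let $\mathcal R$ be the space of scalar polynomials of degree at most $m$. Write $J_xF$ for the Taylor polynomial of order $m$ at $x$, and put $q\odot_xP=J_x(qP)$.

A **convex bundle** is a family $K=(K_x)_{x\in\mathbb R^n}$ of nonempty closed convex subsets of $\mathcal P$ such that
$$P+q\odot_x(P'-P'')\in K_x\qquad\text{for }P,P',P''\in K_x,\ q\in\mathcal R,\ q(x)=0.\tag{1}$$
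It is definable if $\{(x,P):P\in K_x\}$ is definable. A $C^m$ map $F$ is a **section on $U$** if $J_xF\in K_x$ for all $x\in U$. A **section** is a section on $\mathbb R^n$.

For example, $K_x$ may be a coset of a submodule of $(\mathcal P,\odot_x)$; these are the bundles of [FL] and [BC]. It may also be $\{P:P(x)\in Y_x\}$ with $Y_x$ closed and convex. Condition (1) is preserved by intersections. It excludes differential equations such as $F'=1/(1+x^2)$, which has no semialgebraic solution.

**Theorem A.** *A definable convex bundle that has a $C^m$ section has a definable $C^m$ section.*

A **modulus** is a nondecreasing function $\omega$ on $[0,\infty)$, positive on $(0,\infty)$, such that $\omega(0)=\omega(0+)=0$ and $\omega(t)/t$ is nonincreasing. Concave moduli of continuity qualify. Put
$$[F]_U=\max_{|\alpha|=m}\ \sup_{x\ne y\in U}\frac{|\partial^\alpha F(x)-\partial^\alpha F(y)|}{\omega(|x-y|)},\qquad [F]=[F]_{\mathbb R^n},$$
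and $\|F\|_{C^{m,\omega}}=\max_{|\alpha|\le m}\sup|\partial^\alpha F|+[F]$.

**Theorem B.** *There is $C=C(m,n,D)$ with the following property. Let $\omega$ be a definable modulus. If a definable convex bundle has a section $F$ with $[F]<\infty$, then it has a definable section $G$ with $[G]\le C[F]$. The same holds with $\|\cdot\|_{C^{m,\omega}}$ in place of $[\cdot]$.*

Taking $K_x=\mathcal P$ wherever there is no constraint gives the following.

**Corollary.** *Consider any of the following problems for $F:\mathbb R^n\to\mathbb R^D$, with definable data on a definable set $X\subset\mathbb R^n$:*

1. *$F=f$ on $X$;*
2. *$AF=b$ on $X$, or $AF\le b$ on $X$;*
3. *$F=f$ on $X$ and $F\ge0$ on $\mathbb R^n$;*
4. *$F(x)\in Y_x$ for $x\in X$, where each $Y_x$ is closed and convex.*

*If there is a $C^m$ solution, there is a definable $C^m$ solution. For definable $\omega$ the same holds in $C^{m,\omega}$, and the norm increases by a factor of at most $C(m,n,D)$.*

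Items 1 and 2 answer the two questions above. Item 1 with $m=1$ proves the conjecture of [PR]. Theorem B with $m=0$ and $\omega(t)=t$ also shows that a definable map on $X\subset\mathbb R^n$ with closed convex values has a definable Lipschitz selection whenever it has a Lipschitz selection.

### Method and credits

Our main tool resembles the Sard-type theorem of Grigoriev and Milman [GM]: a generic parameter value is *uniformly* noncritical, with estimates that persist up to the singular set. They use this to build subvarieties whose tangent spaces are prescribed by a Glaeser bundle.

We prove an analogue for a definable family of functions $F_t$ (Proposition 3.1). For generic $t$, the family is as regular jointly in $(t,w)$ as it is in $w$, with uniform estimates, even at the singularities of $F_t$. We can therefore merge infinitely many local solutions by a substitution $F_{t(w)}(w)$. This replaces Whitney's infinite partition of unity, which is the main obstacle to definability.

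Our proof of the analogue uses definable choice in place of desingularization. Similar choices of a worst point occur in wing lemmas and in [PW]. For a qualitative result on definable $C^k$ families, see [FoK, Appendix A].

Sections 5 and 6 adapt the proof of the finiteness principle by Fefferman [F1, F2] and Fefferman–Israel–Luli [FIL]. The sets $\Gamma_\ell$, the use of Helly's theorem and the induction on sets of monomials are theirs. We also use Hironaka's diagram of initial exponents, as in [BCM]. All of these steps are proved here in the form we need.

## 2. Preliminaries

Constants $c,C,C_0,\dots$ depend only on $m,n,D$ unless we indicate otherwise. Balls $B(x,r)$ are open and Euclidean. We use definable choice, the monotonicity theorem, $C^p$ cell decomposition and basic dimension theory [vdD]. A subset of an open set $T\subset\mathbb R^d$ is **small** if it is definable, closed in $T$, and of dimension less than $d$.

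**Parameters.** A statement holds **uniformly** if, whenever its data form a definable family, the objects it produces can be chosen to form a definable family. The data include $K$ and $\omega$.

Our constructions of definable objects use only first-order definitions, definable choice and cell decomposition. To perform them in a family, take the parameters as the first coordinates in each cell decomposition. Then split the parameter set into finitely many definable pieces on which the finite choices are constant. We suppress these parameters from the notation.

**Norms on jets.** For $P\in\mathcal P$ and $r>0$ put
$$P^{x,r}(\xi)=\frac{P(x+r\xi)}{r^m\omega(r)},$$
and let $|P|_{x,r}$ be the largest absolute value of a coefficient of $P^{x,r}$. For $\lambda\ge1$,
$$|P|_{x,\lambda r}\le|P|_{x,r}\le\lambda^{m+1}|P|_{x,\lambda r},\qquad |P|_{y,r}\le C\Big(1+\frac{|x-y|}r\Big)^m|P|_{x,r}.$$
We use these comparisons without comment. Put $\|F\|_{x,r}=|J_xF|_{x,r}+[F]_{B(x,r)}$. Note also that
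$$\omega(r)\min(t/r,1)\le\omega(t).\tag{2}$$

**Lemma 2.1.** *Let $B$ be a ball or the whole space.*

(a) *If $x,y\in B$ and $r\ge|x-y|$, $r>0$, then $|J_xF-J_yF|_{x,r}\le C[F]_B$.*

(b) *Let $F$ be any map on $B$. Suppose that for each $y\in B$ there is $T_y\in\mathcal P$ with $|F(w)-T_y(w)|\le M|w-y|^m\omega(|w-y|)$ for all $w\in B$. Then $F$ is $C^m$, $J_yF=T_y$, and $[F]_B\le CM$.*

(c) *$\|F\|_{x,r}\le C\big(r^{-m}\omega(r)^{-1}\sup_{B(x,r)}|F|+[F]_{B(x,r)}\big)$.*

(d) *If $|\partial^\alpha u|\le\Lambda r^{-|\alpha|}$ on $B(x,r)$ for $|\alpha|\le m+1$, then $\|uF\|_{x,r}\le C\Lambda\|F\|_{x,r}$.*

*Proof.* Parts (a) and (c) follow from Taylor's theorem and the equivalence of norms on $\mathcal P$. Part (d) follows from Leibniz's rule and (2).

For (b), let $y,z\in B$ and $r=|y-z|>0$. The set $B\cap B(y,r)$ contains a ball of radius $r/4$, on which $|T_y-T_z|\le CMr^m\omega(r)$. Hence $|T_y-T_z|_{y,r}\le CM$. So the functions $f_\alpha(y)=\partial^\alpha T_y(y)$ are continuous, satisfy $\partial_if_\alpha=f_{\alpha+e_i}$ for $|\alpha|<m$, and obey the required bound for $|\alpha|=m$. ∎

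We record two facts about convexity. First,
$$\sum q_i\odot_xP_i\in K_x\qquad\text{if }P_i\in K_x,\ q_i\in\mathcal R,\ q_i(x)\ge0,\ \sum q_i=1.\tag{3}$$
Indeed, the sum equals $\sum q_i(x)P_i+\sum(q_i-q_i(x))\odot_x(P_i-P_1)$, so (1) applies.

Second, we have **cancellation**. If $X+Y\subset Z+Y$, where $Z$ is compact and convex and $Y$ is bounded and nonempty, then $X\subset Z$. This follows by comparing support functions.

The next lemma is a form of the Yomdin–Gromov estimate; compare [KP].

**Lemma 2.2.** *Let $T\subset\mathbb R^d$ be open, with $d\le n$, and let $g:T\to\mathbb R$ be definable. There is, uniformly, a small set $\Sigma$ such that $g$ is $C^{m+2}$ on $T\setminus\Sigma$ and the following holds for every ball $B(t,s)\subset T\setminus\Sigma$. The function $g$ is monotone on each segment in the ball parallel to a coordinate axis, and*
$$|\partial^\alpha g(t)|\le Cs^{-|\alpha|}\operatorname{osc}_{B(t,s)}g\qquad(1\le|\alpha|\le m+1).$$

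*Proof.* Choose finitely many unit vectors $v$, including the coordinate vectors, such that for each $j\le m+1$ the operators $\partial_v^j$ span the homogeneous constant-coefficient operators of order $j$. Choose $\Sigma$ so that, off $\Sigma$, the function $g$ is $C^{m+2}$ and all $\partial_v^jg$ with $j\le m+2$ have locally constant sign.

Then $f(\tau)=g(t+\tau v)-g(t)$ and its first $m+1$ derivatives are monotone on $(-s,s)$. If $f'$ is monotone on an interval, the mean value theorem gives $|f'|\le2\sup|f|/\eta$ at distance more than $\eta$ from the endpoints. Iterate this with $\eta=s/(m+2)$. ∎

## 3. A Sard-type theorem for definable families

**Proposition 3.1.** *Let $T\subset\mathbb R^d$ be open and definable, with $d\le n$. Let $\omega$ be a definable modulus, $M>0$ and $L\ge1$. Let $(F_t)_{t\in T}$ be a definable family in $C^m(\mathbb R^n,\mathbb R^D)$ with $[F_t]\le M$. Let $\gamma:T\to\mathbb R^n$ and $r:T\to(0,\infty)$ be definable. Then there is, uniformly, a small set $\Sigma\subset T$ with the following property.*

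*Let $t_0\in T$, $x_0\in\mathbb R^n$ and $r_0=r(t_0)$. Suppose that $B(t_0,8r_0)\subset T\setminus\Sigma$ and that, for all $t$ in this ball,*
$$\tfrac12r_0\le r(t)\le2r_0,\qquad|\gamma(t)-x_0|\le Lr_0,\qquad|J_{x_0}(F_t-F_{t_0})|_{x_0,r_0}\le M.$$
*Then $\Phi(t,w)=F_t(w)-F_{t_0}(w)$ is $C^m$ on $B((t_0,x_0),r_0/4)\subset\mathbb R^{d+n}$, and*
$$\|\Phi\|_{(t_0,x_0),r_0/4}\le C(L)M.$$

*Proof.* Replacing $\omega$ by $M\omega$, assume $M=1$. Constants in this proof may depend on $L$. Let $C_1$ be a constant to be specified.

Call $(t,z)\in T\times\mathbb R^n$ *regular* if there is a polynomial $\Pi$ of degree at most $m$ on $\mathbb R^{d+n}$ such that
$$|F_s(w)-\Pi(s,w)|\le C_1\varrho^m\omega(\varrho)\quad\text{whenever }s\in T,\ \ \varrho:=|(s,w)-(t,z)|\le r(t).$$
Otherwise call it *critical*. This is a definable condition.

Choose definably $z(t)$ with $|z(t)-\gamma(t)|\le(2L+2)r(t)$, in such a way that $(t,z(t))$ is critical whenever such a choice is possible. Put $P(t)=J_{z(t)}F_t$. Off a small set, $P:T\to\mathcal P$ is $C^{m+1}$, and we define $b_{i,\beta}$ by
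$$\partial_{t_i}P(t)(w)=\sum_{|\beta|\le m}b_{i,\beta}(t)\,(w-z(t))^\beta.\tag{4}$$
Enlarge this small set to a small set $\Sigma$ for which Lemma 2.2 holds for all components of $z$ and of the $b_{i,\beta}$.

Let $t_0,x_0$ be as in the statement. The conclusions of Lemma 2.2 are invariant under scaling, so in the following estimates we may assume $r_0=\omega(r_0)=1$. For $t\in B(t_0,8)$, the hypotheses and Lemma 2.1(a) give
$$|z(t)-x_0|\le C,\qquad|P(t)-J_{x_0}F_{t_0}|_{x_0,1}\le C.\tag{5}$$

Put $\eta=1/(m+1)$. We claim that $|b_{i,\beta}|\le C$ on $B(t_0,5+|\beta|\eta)$, and prove this by downward induction on $|\beta|$. Fix $t$ in that ball, and work with one of the $D$ components. By (5) and the mean value theorem, there are points $t^\pm$ on the segments from $t$ to $t\pm\eta e_i$ with
$$|\partial_w^\beta\partial_{t_i}P(t^\pm)(x_0)|\le C.$$
By (4), this derivative equals $\beta!\,b_{i,\beta}(t^\pm)$ plus a combination, with bounded coefficients, of the $b_{i,\beta'}(t^\pm)$ with $|\beta'|>|\beta|$. These are bounded by induction. So $|b_{i,\beta}(t^\pm)|\le C$, and monotonicity on $[t^-,t^+]$ proves the claim.

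By Lemma 2.2, the derivatives of $z$ and of the $b_{i,\beta}$ of orders $1,\dots,m+1$ are bounded by $C$ on $B(t_0,4)$. Put $\Psi(s,w)=P(s)(w)$. Its derivatives of order $m+1$ in $w$ alone vanish. Its other derivatives of order $m+1$ are derivatives of (4). So all of them are bounded by $C$ on $B(t_0,4)\times B(x_0,5L+7)$.

Now let $t\in B(t_0,1)$, and let $(s,w)$ be at distance $\varrho\le r(t)\le2$ from $(t,z(t))$. Then $|w-z(s)|\le C\varrho$. Taylor's theorem for the single function $F_s$ gives
$$|F_s(w)-\Psi(s,w)|\le C\varrho^m\omega(\varrho).$$
Also, $\Psi(s,w)$ differs from the Taylor polynomial of $\Psi$ of order $m$ at $(t,z(t))$ by at most $C\varrho^{m+1}\le C\varrho^m\omega(\varrho)$.

None of these constants depends on $C_1$. So if $C_1$ was chosen large enough, $(t,z(t))$ is regular. By the choice of $z(t)$, *every* $(t,z)$ with $|z-\gamma(t)|\le(2L+2)r(t)$ is then regular.

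In particular, all points of $B((t_0,x_0),1/4)$ are regular, and this ball has diameter $1/2\le r(t)$. By Lemma 2.1(b), $\Phi$ is $C^m$ there, with seminorm at most $C$. Finally $|\Phi|\le C$ there, because $\|F_t-F_{t_0}\|_{x_0,1}\le3$. Lemma 2.1(c) completes the proof. ∎

Substituting a function for the parameter preserves the constraints. The module structure plays a related role in [FL, Lemma 5.1].

**Lemma 3.2.** *Let $K$ be a convex bundle. Suppose that $\Phi(t,w)$ is $C^m$ near $(t_0,y)$ and that $J_y\Phi(t,\cdot)\in K_y$ for all $t$ near $t_0$. If $\tau$ is $C^m$ near $y$ and $\tau(y)=t_0$, then the jet at $y$ of $w\mapsto\Phi(\tau(w),w)$ belongs to $K_y$.*

*Proof.* Let $L_\nu$ be the Lagrange polynomials of degree at most $m$ for the nodes $\nu\in\mathbb N^d$, $|\nu|\le m$. For small $h>0$ put
$$\Phi_h(t,w)=\sum_\nu L_\nu\big((t-t_0)/h\big)\,\Phi(t_0+h\nu,w).$$
We have $\sum L_\nu=1$, and $L_\nu(0)\in\{0,1\}$ because $0$ is a node. By (3), the jet of $\Phi_h(\tau(w),w)$ at $y$ belongs to $K_y$.

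Let $|\alpha|+|\beta|\le m$. The function $\partial_w^\beta\Phi(t,y)$ is a polynomial in $t$ of degree at most $m-|\beta|$ plus $o(|t-t_0|^{m-|\beta|})$. Interpolation reproduces the polynomial. The remainder contributes $o(h^{m-|\beta|-|\alpha|})$ to $\partial_t^\alpha\partial_w^\beta\Phi_h(t_0,y)$.

So the $m$-jet of $\Phi_h$ at $(t_0,y)$ tends to that of $\Phi$ as $h\to0$. The lemma follows from the chain rule, since $K_y$ is closed. ∎

## 4. Definable gluing

**Theorem 4.1.** *Let $K$ be a convex bundle, $\omega$ a modulus, $\delta:\mathbb R^n\to[0,\infty)$ a $1$-Lipschitz function, and $(P_x)_{x\in\mathbb R^n}$ a family in $\mathcal P$, all definable. Put $\Omega=\{\delta>0\}$ and let $M>0$. Assume the following.*

- *$|P_x-P_y|_{x,\delta(x)+|x-y|}\le M$ for $x\ne y$.*
- *$P_x\in K_x$ for $x\notin\Omega$.*
- *There is a definable family $(F_x)_{x\in\Omega}$ in $C^m(\mathbb R^n,\mathbb R^D)$ such that $F_x$ is a section on $B(x,\delta(x))$, $[F_x]\le M$, and $|J_xF_x-P_x|_{x,\delta(x)}\le M$.*

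*Then there is, uniformly, a definable section $F$ with $[F]\le CM$ and $|J_xF-P_x|_{x,r}\le CM$ for all $x$ and all positive $r\ge\delta(x)$.*

*Proof.* Assume $M=1$. A **patch** with constant $\Lambda\ge2$ is a pair of definable maps $\theta\in C^{m+1}(\Omega)$ and $G\in C^m(\Omega,\mathbb R^D)$ such that, for all $y\in\Omega$:

- **(P1)** $\theta(y)\ge0$, and $|\partial^\alpha\theta(y)|\le\Lambda\delta(y)^{-|\alpha|}$ for $|\alpha|\le m+1$.
- **(P2)** $|J_y(G-\theta P_y)|_{y,\delta(y)}\le\Lambda$ and $[G-\theta P_y]_{B(y,\delta(y)/\Lambda)}\le\Lambda$.
- **(P3)** $(J_y\theta,J_yG)$ is a finite sum of pairs $(q,q\odot_yP)$ with $P\in K_y$, $q\in\mathcal R$ and $q(y)\ge0$.

All patches below have constants depending only on $m,n,D$. By Lemma 2.1(d), a patch multiplied by a definable function satisfying (P1) is a patch. A finite sum of patches is a patch if at each point at most $C$ summands have nonzero jets. The total number of summands does not matter, since each inequality involves jets at no more than two points.

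For $X\subset\Omega$ put $\mathcal N(X,c)=\bigcup_{x\in X}B(x,c\delta(x))$.

**Claim.** For $-1\le d\le n$ there is $c_d\in(0,\frac12]$ such that every definable $X\subset\Omega$ of dimension at most $d$ has a patch with $\theta\ge1$ on $\mathcal N(X,c_d)$.

For $d=-1$ the set is empty, and we take the zero patch and $c_{-1}=\frac12$. Let $d\ge0$, and put
$$c=c_{d-1},\qquad\kappa=\frac c{32n},\qquad c_d=\frac\kappa{16n}.$$

*Step 1: decomposition into graphs.* Every $d$-plane is the graph, over some coordinate $d$-plane, of a linear map whose entries have absolute value at most $1$. To see this, choose a largest minor and use Cramer's rule.

Partition $X$ into $C^1$ cells, and sort the points of the $d$-dimensional cells according to the coordinate plane that works for their tangent space. We may add $2^n$ patches, so we may assume that a single coordinate projection $\pi:\mathbb R^n\to\mathbb R^d$ works.

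By cell decomposition, $X$ is then the union of a set of dimension less than $d$ and finitely many graphs $\gamma(T)$. Here the $T\subset\mathbb R^d$ are open cells, any two of them equal or disjoint, and each $\gamma$ is $C^1$ with $\pi\gamma=\mathrm{id}$ and $\|D\gamma\|\le n$. Put $r_\gamma=\kappa\,\delta\circ\gamma$.

The hypotheses of the theorem give a constant $C_2\ge1$ such that
$$\|F_{x'}-P_y\|_{y,\kappa\delta(x)}\le C_2\qquad\text{if }x\in\Omega\text{ and }|x'-x|,\,|y-x|\le\delta(x)/8.\tag{6}$$
For each $\gamma$, apply Proposition 3.1 to $F_{\gamma(t)}$, $\gamma$ and $r_\gamma$, with $M=2C_2$ and $L=8n+1$. Apply Lemma 2.2 to $r_\gamma$ and to the components of $\gamma$.

Subdivide the bases, discarding sets of dimension less than $d$, so that they avoid all the resulting small sets. Arrange also that for any two graphs over the same base $T$, the inequality
$$|\gamma(t)-\gamma'(t)|\ge\frac1{8n}\min\big(r_\gamma(t),r_{\gamma'}(t)\big)\tag{7}$$
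holds everywhere or nowhere on $T$. Over each $T$, select a maximal family of graphs in which distinct members satisfy (7).

Let $Z$ consist of the points of $X$ that lie on none of the graphs, selected or not, together with the points of $\Omega$ in the frontiers $\overline{\gamma(T)}\setminus\gamma(T)$. Then $\dim Z<d$. By induction there is a patch $(\theta_0,G_0)$ with $\theta_0\ge1$ on $\mathcal N:=\mathcal N(Z,c)$.

*Step 2: the graphs are large away from $\mathcal N$.* Let $t\in T$, $x=\gamma(t)$ and $r=r_\gamma(t)$. We show that
$$B(x,r)\not\subset\mathcal N\quad\Longrightarrow\quad B(t,8r)\subset T.\tag{8}$$
Suppose the conclusion fails. Follow the segment from $t$ to a nearest point outside $T$. Along it $\gamma$ converges to a frontier point $z$ with $|z-x|\le8nr=c\delta(x)/4$. Then $\delta(z)\ge\frac78\delta(x)$, so $z\in Z$ and $B(x,r)\subset B(z,c\delta(z))\subset\mathcal N$. This proves (8).

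When $B(t,8r)\subset T$, the map $\gamma$ is $n$-Lipschitz on this ball. So on this ball
$$|\gamma-x|\le8nr\le\delta(x)/8,\qquad\tfrac78r\le r_\gamma\le\tfrac98r.\tag{9}$$

*Step 3: a patch for each selected graph.* Fix a semialgebraic $C^{m+1}$ function $h:\mathbb R\to[0,1]$ equal to $1$ on $(-\infty,\frac12]$ and to $0$ on $[1,\infty)$. For a selected $\gamma$ and $y\in\Omega\cap\pi^{-1}T$ put
$$\theta_\gamma(y)=h(\theta_0(y))\,h\!\left(\frac{|y-\gamma(\pi y)|^2}{r_\gamma(\pi y)^2}\right),\qquad f_\gamma(y)=F_{\gamma(\pi y)}(y),\qquad G_\gamma=\theta_\gamma f_\gamma.$$
Extend $\theta_\gamma$ and $G_\gamma$ by zero to $\Omega$.

Suppose $\theta_\gamma(y)\ne0$. Put $t=\pi y$, $x=\gamma(t)$, $r=r_\gamma(t)$ and $B_y=B(y,r/8)$. Then $y\in B(x,r)\setminus\mathcal N$, so (8) and (9) apply. By Lemma 2.2, $\theta_\gamma$ satisfies (P1) on $B_y$.

By (6) and (9), Proposition 3.1 applies with $(t_0,x_0)=(t,y)$. Restricting to the points $(\pi w,w)$ and using (6) again, we find that $f_\gamma$ is $C^m$ on $B_y$ and that
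$$\|f_\gamma-P_y\|_{y,r/8}\le C.$$
Each $F_{\gamma(s)}$ with $s\in B(t,8r)$ is a section on $B_y$, by (9). So $f_\gamma$ is a section on $B_y$, by Lemma 3.2.

For any $y'\in\Omega$, either $\theta_\gamma$ vanishes on $B(y',\kappa\delta(y')/100)$, or that ball is contained in one of the balls $B_y$. By Lemma 2.1(d) and the compatibility of $P_y$ with $P_{y'}$, the pair $(\theta_\gamma,G_\gamma)$ is a patch.

*Step 4: bounded overlap.* Suppose $\theta_\gamma$ does not vanish identically near $y'\in\Omega$. Then $y'$ lies in some $B_y$, so $\pi y'\in T$. By continuity, $|y'-\gamma(\pi y')|\le r_\gamma(\pi y')$.

Thus, for a given $y'$, all such $\gamma$ have the same base. Their points $\gamma(\pi y')$ lie within $2\kappa\delta(y')$ of $y'$. By (7), they are at least $\kappa\delta(y')/(16n)$ apart. So there are at most $C$ of them, and
$$(\theta,G)=2(\theta_0,G_0)+\sum_{\gamma\text{ selected}}(\theta_\gamma,G_\gamma)$$
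is a patch.

*Step 5: covering.* Let $y\in B(x,c_d\delta(x))$ with $x\in X$. If $\theta_0(y)\ge\frac12$, then $\theta(y)\ge1$. Otherwise $y\notin\mathcal N$. Then $x\notin Z$, so $x=\gamma'(t)$ for one of the graphs.

By maximality there is a selected $\gamma$ over the same base with $|\gamma(t)-x|<r/(8n)$, where $r=r_\gamma(t)$. Since $\delta(x)\le2\delta(\gamma(t))$, we get $|y-\gamma(t)|<r/(4n)$. Now (8) and (9) give $\pi y\in T$ and
$$|y-\gamma(\pi y)|\le(1+n)\frac r{4n}\le\frac r2\le\frac47\,r_\gamma(\pi y).$$
Hence $\theta_\gamma(y)=1$. The Claim is proved.

*Conclusion.* Apply the Claim to $X=\Omega$ and put $F=G/\theta$ on $\Omega$. Then $(1,F)$ is a patch, so $F$ is a section on $\Omega$ by (P3) and (3). Put $T_y=J_yF$ for $y\in\Omega$. For $y\notin\Omega$ put $T_y=P_y$ and $F(y)=P_y(y)$. In both cases $|T_y-P_y|_{y,r}\le C$ for all positive $r\ge\delta(y)$.

We check that $|F(w)-T_y(w)|\le C|w-y|^m\omega(|w-y|)$ for all $w\ne y$. If $|w-y|<\delta(y)/\Lambda$, this follows from (P2) and Taylor's theorem. Otherwise $\delta(y),\delta(w)\le C|w-y|$. Then $|T_y-T_w|_{w,|w-y|}\le C$, and the estimate follows because $F(w)=T_w(w)$. Lemma 2.1(b) finishes the proof. ∎

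## 5. Jets that are compatible with finite sets

An **$\omega$-field** on a finite set $S\subset\mathbb R^n$ is a family $P_y\in K_y$, $y\in S$, with $|P_y-P_z|_{y,|y-z|}\le1$ for all $y\ne z$.

If $[F]\le1$ and $J_yF\in K_y$ on $S$, these jets form a $C\omega$-field. Conversely, every $\omega$-field consists of the jets of some $F$ with $[F]\le C$. This is the classical Whitney–Glaeser theorem. For definable $\omega$ it also follows from Theorem 4.1: prescribe the given jets on $S$ and nothing elsewhere, take $\delta=\operatorname{dist}(\cdot,S)$, and let $F_x=P_x$ be the polynomial at a nearest point of $S$.

Sections 5 and 6 prove the following.

**Theorem C (definable finiteness principle).** *There are $k$ and $C$, depending only on $m,n,D$, with the following property. Let $\omega$ be a definable modulus, and let $K$ be a definable convex bundle whose fibre $K_0$ at the origin is a single point. Suppose every set of at most $k$ points carries an $\omega$-field. Then there is, uniformly, a definable section $F$ with $[F]\le C$.*

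Until Theorem C is proved, $K$ is a definable convex bundle with $K_0$ a single point, and all moduli are definable.

Put $N=\dim\mathcal P$, $k_0=0$ and $k_{\ell+1}=(N+1)k_\ell+1$. Let $\Gamma_\ell(x)=\Gamma^\omega_\ell(x)$ be the set of $P$ such that, for every $S$ with $\#S\le k_\ell$, there is an $\omega$-field on $S\cup\{0,x\}$ with $P_x=P$.

The $\omega$-fields on a finite set containing $0$ form a compact convex set. So $\Gamma_\ell(x)$ is a compact convex subset of $K_x$, possibly empty. It decreases with $\ell$ and depends definably on the data.

**Lemma 5.1.** *If $P\in\Gamma_{\ell+1}(x)$ and $y\in\mathbb R^n$, there is $P'\in\Gamma_\ell(y)$ with $|P-P'|_{x,s}\le1$ and $|P-P'|_{y,s}\le1$ for all positive $s\ge|x-y|$.*

*Proof.* For each $S$ with $\#S\le k_\ell$, consider the values $P_y$ of the $\omega$-fields on $S\cup\{0,x,y\}$ with $P_x=P$. They form a compact convex subset of $\mathcal P$. Any $N+1$ of these sets meet, by the definition of $k_{\ell+1}$. By Helly's theorem they all have a common point $P'$. ∎

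**Lemma 5.2.** *There is $C_0\ge1$, and for each $\Lambda\ge1$ there is $\Lambda'=\Lambda'(\Lambda)\ge1$, with the following property. Suppose that $P,P+Q\in\Gamma_\ell^\omega(x)$ and $|Q|_{x,r}\le\Lambda$. Let $q\in\mathcal R$ have coefficients bounded by $\Lambda$, with $\frac14\le q(0)\le\frac34$. Then*
$$P+q\Big(\frac{\cdot-x}r\Big)\odot_xQ\in\Gamma_\ell^{\omega'}(x),\qquad\omega'(t):=C_0\,\omega(t)+\Lambda'\omega(r)\min(t/r,1).$$

It will matter that $C_0$ does not depend on $\Lambda$.

*Proof.* Given $S$, extend the two fields on $S\cup\{0,x\}$ to maps $F$ and $F+G$, with $[F],[G]\le C$, $J_xF=P$ and $J_xG=Q$.

Multiply $q((\cdot-x)/r)$ by a cutoff supported in a sufficiently small ball about $x$. This gives a smooth $u:\mathbb R^n\to[0,1]$ with the same jet at $x$, supported in $B(x,r/2)$, with $|\partial^\alpha u|\le C(\Lambda)r^{-|\alpha|}$ for $|\alpha|\le m+1$. By (3), the jets of $F+uG$ on $S\cup\{0,x\}$ lie in $K$.

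Let $|\alpha|=m$. The function $\partial^\alpha(uG)-u\,\partial^\alpha G$ is bounded by $C(\Lambda)\omega(r)$ and has Lipschitz constant at most $C(\Lambda)\omega(r)/r$. For $y\in B(x,r)$ and any $z$,
$$|(u\,\partial^\alpha G)(y)-(u\,\partial^\alpha G)(z)|\le|\partial^\alpha G(y)-\partial^\alpha G(z)|+C(\Lambda)\omega(r)\,|u(y)-u(z)|.$$
So the increments of $\partial^\alpha(F+uG)$ over distance $t$ are at most $C\omega(t)+C(\Lambda)\omega(r)\min(t/r,1)$. Apply Lemma 2.1(a) with this modulus. ∎

### Labels

Let $\mathcal M$ be the monomial basis $\{\xi^\alpha e_i\}$ of $\mathcal P$, and write $|a|$ for the degree of $a\in\mathcal M$. Order $\mathcal M$ lexicographically by $(|\alpha|,\alpha,i)$.

A **label** is a set $A\subset\mathcal M$ such that $\xi_ia\in A$ for all $i$ whenever $a\in A$ and $|a|<m$. For distinct labels write $A'\prec A$ if the least element of their symmetric difference lies in $A'$. This is a total order.

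Let $\pi_A:\mathcal P\to\mathbb R^A$ extract the coefficients indexed by $A$, and put $V_A=\ker\pi_A$. For a label $A$, the space $V_A$ is invariant under translations and dilations of the variable. So for all $x$ and $r$,
$$P\in V_A\iff\pi_AP^{x,r}=0.$$
Put $A_{<j}=\{a\in A:|a|<j\}$.

**Lemma 5.3.** *Given $H,R\ge1$, there are $c_*>0$ and $\Lambda\ge1$, depending only on $H,R,m,n,D$, with the following property. Let $A$ be a label, let $1\le j\le m$, and let $b\in\mathcal M\setminus A$ with $|b|<j$. Put $\nu=\#A_{<j}+1$. Let $G_1,\dots,G_\nu\in\mathcal P$ have coefficients bounded by $H$. Suppose that the square matrix of their coefficients indexed by $A_{<j}\cup\{b\}$ has determinant of absolute value at least $1$.*

*Then there is a label $A'\prec A$ such that the set*
$$Y=\Big\{\pi_{A'}\Big(\frac1\nu\sum p_i\odot_0G_i\Big):\ p_i\in\mathcal R\text{ has coefficients bounded by }\Lambda,\ |p_i(0)|\le\tfrac14\Big\}$$
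*contains the box*
$$\mathcal B=\{v\in\mathbb R^{A'}:\ |v_a|\le c_*\text{ for }|a|<m,\ \ |v_a|\le R\text{ for }|a|=m\}.$$

*Proof.* First fix the tuple $(G_i)$. Let $I$ be the submodule of $(\mathcal P,\odot_0)$ that it generates. The initial monomial of a nonzero polynomial is its least monomial with a nonzero coefficient. The set $\operatorname{in}I$ of initial monomials of elements of $I$ is a label. Let $A'\subset\operatorname{in}I$ be the label generated by $(\operatorname{in}I)_{<j}$.

For every initial segment $\sigma$ of $\mathcal M_{<j}$, Gaussian elimination and the determinant hypothesis give
$$\#(A'\cap\sigma)=\#(\operatorname{in}I\cap\sigma)=\dim\pi_\sigma I\ge\#\big((A\cup\{b\})\cap\sigma\big).$$
Thus $\#(A'\cap\sigma)\ge\#(A\cap\sigma)$, with strict inequality for $\sigma=\mathcal M_{<j}$. Hence $A'\prec A$.

Since $A'\subset\operatorname{in}I$, triangularity gives $\pi_{A'}I=\mathbb R^{A'}$. Each $a\in A'$ of degree $m$ has the form $\xi_ia'$ with $a'\in A'$. So $a$ is the initial monomial of some $\xi_i\odot_0G$ with $G\in I$, and this element is homogeneous of degree $m$. By triangularity again, every vector of $\mathbb R^{A'}$ supported in degree $m$ equals $\pi_{A'}\sum p_i\odot_0G_i$ for some $p_i$ with $p_i(0)=0$.

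Split a vector into its part of degree $m$ and its part of lower degree. The previous paragraph shows that $Y\supset2\mathcal B$ when $c_*$ is small and $\Lambda$ is large.

For a nearby tuple, form the set $Y'$ with the same $A'$ and $\Lambda$. Then $2\mathcal B\subset Y\subset Y'+\mathcal B$, so $\mathcal B\subset Y'$ by cancellation. The admissible tuples form a compact set, and there are finitely many choices of $A,j,b$. A finite subcover gives uniform $c_*$ and $\Lambda$. ∎

## 6. Proof of Theorems C and B

Call $(\omega,x,r,P^*)$ **$(A,\ell,R,H)$-flexible** if for every $v\in\mathbb R^A$ with $|v|_\infty\le R$ there is $P\in\Gamma_\ell^\omega(x)$ with
$$\pi_A(P-P^*)^{x,r}=v,\qquad|P-P^*|_{x,r}\le H.$$

**Proposition 6.1.** *For each label $A$ there are $\ell_A$ and $R_A\ge1$, depending only on $A,m,n,D$, with the following property. If $H\ge1$ and $(\omega,x_0,r_0,P^*)$ is $(A,\ell_A,R_A,H)$-flexible, then there is, uniformly, a definable $F\in C^m(\mathbb R^n,\mathbb R^D)$ that is a section on $B(x_0,r_0)$ and satisfies*
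$$[F]\le C(H),\qquad|J_{x_0}F-P^*|_{x_0,r_0}\le C(H).$$

*Proof.* We use induction on $A$ with respect to $\prec$. Let $\ell$ and $R$ be the maxima of $\ell_{A'}$ and $R_{A'}$ over $A'\prec A$. For the least label, take $\ell=0$ and $R=1$. Put $\ell_A=\ell+2$, $R_1=2NR$ and $V=V_A$. Let $X$ be the closed ball with centre $x_0$ and radius $2r_0$.

**Step 1: transport to nearby points.** For $y\in X$ consider the compact convex set
$$\{\pi_A(P-P^*)^{x_0,r_0}:\ P\in\Gamma_{\ell+1}(y),\ |P-P^*|_{x_0,r_0}\le H+2^{m+1}\}.$$
By flexibility and Lemma 5.1, each point of the cube $|v|_\infty\le R_A$ is within $2^{m+1}$ of this set in the maximum norm. By cancellation, the set contains the cube $|v|_\infty\le R_A-2^{m+1}$.

Choose $R_A=CR_1+2^{m+1}$ with $C$ large. Then for each $Q$ with $|Q|_{y,r_0}\le R_1$ there is $P\in\Gamma_{\ell+1}(y)\cap(P^*+Q+V)$ with $|P-P^*|_{y,r_0}\le H_1$. Here $H_1\ge1$ is a constant multiple of $H$.

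So we can choose definably $P_y$ and $Q^\pm_{y,a}$, for $y\in X$ and $a\in A$, such that
$$P_y\in\Gamma_{\ell+1}(y)\cap(P^*+V),\qquad|P_y-P^*|_{y,r_0}\le H_1,$$
$$P_y+Q^\pm_{y,a}\in\Gamma_{\ell+1}(y),\qquad\pi_A(Q_{y,a}^\pm)^{y,r_0}=\pm R_1\pi_Aa,\qquad|Q^\pm_{y,a}|_{y,r_0}\le H_2:=2H_1.$$

For $0<r\le r_0$ put
$$Q^\pm_{y,a}(r)=\frac{r^{m-|a|}\omega(r)}{r_0^{m-|a|}\omega(r_0)}\,Q^\pm_{y,a}.$$
By convexity, $P_y+Q^\pm_{y,a}(r)\in\Gamma_{\ell+1}(y)$. The coefficients at a monomial $b$ satisfy
$$\big(Q^\pm_{y,a}(r)^{y,r}\big)_b=(r/r_0)^{|b|-|a|}\,\big((Q^\pm_{y,a})^{y,r_0}\big)_b.\tag{10}$$
In particular, $\pi_AQ^\pm_{y,a}(r)^{y,r}=\pm R_1\pi_Aa$. A coefficient in (10) can exceed $H_2$ in absolute value only if $|b|<|a|$ and $b\notin A$.

**Step 2: free radii.** Put $H_3=2H_2+4R$. Call $r\in(0,r_0]$ **free at $y$** if at least one of the following holds.

- **(α)** $|Q^\pm_{y,a}(r)|_{y,r}>H_2$ for some $a\in A$ and some sign.
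- **(β)** There is $E\in V$ with $P_y+E\in\Gamma_\ell(y)$ and $|E|_{y,r}\ge H_3$.

Both conditions persist when $r$ decreases; for (α) this follows from (10). Let $\rho(y)\in[0,r_0]$ be the supremum of the free radii, or $0$ if there are none. This is a definable function. For the least label $A=\mathcal M$ there are no free radii.

By taking convex combinations of $0$ and the $Q^\pm_{y,a}(r)$, we obtain the following.

> **(∗)** If (α) fails at $(y,r)$ and $|v|_\infty\le2R$, there is $Q$ with $P_y+Q\in\Gamma_\ell(y)$, $\pi_AQ^{y,r}=v$ and $|Q|_{y,r}\le H_2$.

**Step 3: compatibility above the free radii.** We claim that
$$|P_y-P_z|_{y,s}\le C(H)\qquad\text{for }y\ne z\text{ in }X,\ \ s=\rho(y)+|y-z|.\tag{11}$$
If $s>r_0$, this follows from Step 1. Otherwise $s$ is not free at $y$. Lemma 5.1 gives $P'\in\Gamma_\ell(y)$ with $|P'-P_z|_{y,s}\le1$. Since $P_z-P_y\in V$, the vector $v=\pi_A(P'-P_y)^{y,s}$ satisfies $|v|_\infty\le1$.

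Take $Q$ from (∗) for $-v$ at radius $s$, and put $E=\frac12(P'-P_y+Q)$. Then $E\in V$ and $P_y+E\in\Gamma_\ell(y)$. As (β) fails, $|E|_{y,s}<H_3$. So $|P_z-P_y|_{y,s}\le2H_3+H_2+1$, which proves (11).

**Step 4: local solutions at free radii.** We claim that there is $\varepsilon=\varepsilon(H)\in(0,1]$ and a definable family $F_{y,r}$ in $C^m(\mathbb R^n,\mathbb R^D)$, indexed by the pairs with $r$ free at $y$, such that
$$F_{y,r}\text{ is a section on }B(y,\varepsilon r),\qquad[F_{y,r}]\le C(H),\qquad|J_yF_{y,r}-P_y|_{y,r}\le C(H).\tag{12}$$
All choices below are made definably in $(y,r)$, and the induction hypothesis is applied with $(y,r)$ as additional parameters.

We first choose $E$, $b$ and $j$.

- If (α) holds, take $a$ of least degree $j$ for which it holds. Let $E$ be the corresponding $Q^\pm_{y,a}(r)$, scaled down so that $|E|_{y,r}=H_2$. A largest coefficient of $E^{y,r}$ occurs at some $b\notin A$ with $|b|<j$.
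- If (α) fails, take $E$ from (β), scaled down so that $|E|_{y,r}=H_3$. A largest coefficient of $E^{y,r}$ occurs at some $b\notin A$. Put $j=m$.

In both cases $P_y+E\in\Gamma_\ell(y)$, and the coefficients of $E^{y,r}$ indexed by $A_{<j}$ vanish.

*Case 1: $|b|=m$.* Then (α) fails, $E\in V$, and $A'=A\cup\{b\}$ is a label with $A'\prec A$. Put $\bar P=P_y+E/4$.

Given $v\in\mathbb R^A$ with $|v|_\infty\le R$, take $Q$ from (∗) for $2v$. For $0\le\lambda\le1$, the polynomial $P=P_y+\frac12Q+\frac\lambda2E$ belongs to $\Gamma_\ell(y)$. It satisfies $\pi_A(P-\bar P)^{y,r}=v$ and $|P-\bar P|_{y,r}\le H_3$.

As $\lambda$ varies, the coefficient of $(P-\bar P)^{y,r}$ at $b$ covers an interval of half-length $H_3/4=H_2/2+R$, whose centre has absolute value at most $H_2/2$. This interval contains $[-R,R]$. So $(\omega,y,r,\bar P)$ is $(A',\ell,R,H_3)$-flexible, and the induction hypothesis gives (12).

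*Case 2: $|b|<m$.* Then $|b|<j$. Let $G_1,\dots,G_\nu$ be the polynomials $Q^+_{y,a}(r)$ for $a\in A_{<j}$, followed by $E$. They satisfy $P_y+G_i\in\Gamma_\ell(y)$ and $|G_i|_{y,r}\le H_3$. The coefficients of the $G_i^{y,r}$ indexed by $A_{<j}\cup\{b\}$ form a triangular matrix, whose determinant has absolute value at least $R_1^{\nu-1}H_2\ge1$.

Apply Lemma 5.3 to the $G_i^{y,r}$, with $H_3$ and $(C_0+1)R$ in place of $H$ and $R$. We obtain $c_*$, $\Lambda$, a label $A'\prec A$ and a box $\mathcal B$. Put $\bar P=P_y+\frac1{2\nu}\sum G_i$.

For $p_i$ as in Lemma 5.3, apply Lemma 5.2 to $P_y$, $G_i$ and $q=\frac12+p_i$, with the constant $\max(\Lambda+1,H_3)$. Averaging over $i$ gives
$$\bar P+\frac1\nu\sum_ip_i\Big(\frac{\cdot-y}r\Big)\odot_yG_i\in\Gamma_\ell^{\omega'}(y).$$
Here $\omega'$ is the modulus in Lemma 5.2, with $\Lambda'=\Lambda'(H)$. By (2), $\omega\le\omega'\le(C_0+\Lambda')\omega$. So every $v\in\mathcal B$ equals $\pi_{A'}(P-\bar P)^{y,r}$ for some $P\in\Gamma_\ell^{\omega'}(y)$ with $|P-\bar P|_{y,r}\le C(H)$. These coefficients and norms are still computed with $\omega$.

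Put
$$\varepsilon=\min\Big(\frac1{\Lambda'},\ \frac{c_*}{(C_0+1)R}\Big).$$
Then $\omega'(\varepsilon r)\le(C_0+1)\omega(r)$. Suppose a coefficient at $a$ has absolute value at most $R$ in the normalization given by $(\omega',y,\varepsilon r)$. In the normalization given by $(\omega,y,r)$ it has absolute value at most
$$R\,\varepsilon^{m-|a|}\,\frac{\omega'(\varepsilon r)}{\omega(r)}\le(C_0+1)R\,\varepsilon^{m-|a|}.$$
This is within the bounds that define $\mathcal B$.

Hence $(\omega',y,\varepsilon r,\bar P)$ is $(A',\ell,R,C(H))$-flexible. Apply the induction hypothesis. Since $\omega'$ and $\omega$ are comparable and $|\bar P-P_y|_{y,r}\le H_3$, we obtain (12).

**Step 5: gluing.** For $y\notin X$, let $P_y$ be the polynomial attached to the point of $X$ nearest to $y$. For $y\in\mathbb R^n$ put
$$\delta_1(y)=\inf_{w\in X}\big(\rho(w)+|y-w|\big),\qquad\delta=\varepsilon\delta_1/2.$$
These functions are definable and $1$-Lipschitz. Let $K'$ equal $K$ on $B(x_0,r_0)$ and $\mathcal P$ elsewhere. We check the hypotheses of Theorem 4.1 for $K'$, with $M=C(H)$.

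Projection onto $X$ does not increase the distance to a point $w\in X$. So (11) gives $|P_w-P_y|_{w,s}\le C(H)$ for all $w\in X$, all $y\in\mathbb R^n$ and all positive $s\ge\rho(w)+|w-y|$.

Given $y\ne z$, put $s=\delta_1(y)+|y-z|$, and choose $w\in X$ with $\rho(w)+|w-y|\le s$. Then $\rho(w)+|w-z|\le2s$. Comparing both $P_y$ and $P_z$ with $P_w$ gives $|P_y-P_z|_{y,s}\le C(H)$. This yields the first hypothesis.

If $\delta(y)=0$, then $y\in X$ and $P_y\in K_y\subset K'_y$.

If $y\in X$ and $\delta(y)>0$, then $r=\delta_1(y)/2$ is less than $\rho(y)$, hence free at $y$. Take $F_y=F_{y,r}$ from (12).

If $y\notin X$, then $\delta(y)\le r_0+\operatorname{dist}(y,X)=\operatorname{dist}(y,B(x_0,r_0))$. So $K'$ imposes no condition on $B(y,\delta(y))$, and we take $F_y=P_y$.

Theorem 4.1 gives, uniformly, a definable section $F$ of $K'$ with $[F]\le C(H)$. Since $\delta(x_0)\le r_0$, it also gives $|J_{x_0}F-P_{x_0}|_{x_0,r_0}\le C(H)$. As $|P_{x_0}-P^*|_{x_0,r_0}\le H_1$, the induction is complete. ∎

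**Proof of Theorem C.** Write $K_0=\{P^*\}$. Take $\ell=\ell_\emptyset$ and $k=k_\ell+1$. The hypothesis gives $P^*\in\Gamma_\ell(0)$. So $(\omega,0,r,P^*)$ is $(\emptyset,\ell,R_\emptyset,1)$-flexible for every $r>0$.

Put $\delta(x)=1+|x|$. Proposition 6.1 with $r_0=2\delta(x)$ gives a definable family $F_x$ with $[F_x]\le C$, where $F_x$ is a section on $B(0,2\delta(x))\supset B(x,\delta(x))$. Since $J_0F_x=P^*$, Lemma 2.1(a) gives $|J_xF_x-P^*|_{x,\delta(x)}\le C$. Apply Theorem 4.1 with $P_x=P^*$ for all $x$. ∎

**Proof of Theorem B.** If $[F]=0$, then $F$ is a polynomial. Otherwise replace $K_0$ by $\{J_0F\}$ and apply Theorem C with the modulus $C[F]\,\omega$. The jets of $F$ supply the required fields. This proves the statement about seminorms.

Now let $M=\|F\|_{C^{m,\omega}}<\infty$. With respect to the modulus $\omega_1=\min(\omega,1)$, the seminorm of $F$ is at most $2M$. Apply the statement just proved to $\omega_1$ and the convex bundle $K_x\cap\{P:|P(x)|\le M\}$. We get a definable section $G$ with $|G|\le M$ and $\omega_1$-seminorm at most $CM$. Its $\omega$-seminorm is no larger. Lemma 2.1(c), applied on unit balls with $\omega_1(1)\le1$, bounds all its derivatives of order at most $m$ by $CM$. ∎

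## 7. Proof of Theorem A

The modulus of continuity of the derivatives of a given $C^m$ section need not be dominated by a definable modulus. But Theorem C involves only $k$ points at a time, and hence only boundedly many distances. This lets us find a definable modulus that suffices.

**Lemma 7.1.** *Let $K$ be a definable convex bundle with a $C^m$ section $F$, and let $k\ge1$. There are a definable modulus $\omega$ and a definable function $M(t)\ge1$ such that, for all large $t$, every $S\subset B(0,t)$ with $\#S\le k$ carries an $M(t)\omega$-field.*

*Proof.* Consider a family $P_y\in K_y$, $y\in S$. For $y\ne z$ and $s=|y-z|$, let $\Delta(y,z)$ be the largest absolute value of a coefficient of $s^{-m}(P_y-P_z)(y+s\xi)$. The family is an $\omega$-field exactly when $\Delta(y,z)\le\omega(|y-z|)$ for all $y\ne z$.

For $\varepsilon,\eta\in(0,1]$, say that the family meets the **requirement** $(\varepsilon,\eta)$ if, for all distinct $y,z\in S\cap B(0,1/\varepsilon)$,
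$$\Delta(y,z)\le1/\eta,\qquad\text{and}\qquad\Delta(y,z)\le\varepsilon\ \text{ when }|y-z|\le\eta.$$
A requirement becomes weaker when $\varepsilon$ increases or $\eta$ decreases. By Taylor's theorem and uniform continuity on compact sets, for each $\varepsilon$ there is $\eta$ such that the jets of $F$ meet $(\varepsilon,\eta)$ on every $S$.

Put $p=k^2$. Let $W_p$ be the set of lists of $p$ requirements such that every $S$ with $\#S\le k$ carries a family meeting all of them. For $j<p$, let $W_j$ be the set of lists of length $j$ with the following property: for every $\varepsilon$ there is $\eta$ such that appending $(\varepsilon,\eta)$ gives a list in $W_{j+1}$.

Each $W_j$ is definable and is closed under weakening entries. By downward induction, $W_j$ contains every list of $j$ requirements met by the jets of $F$. In particular $W_0$ contains the empty list.

We show by induction on $j$ that there are $e\in(0,1]$ and a definable nondecreasing $\varphi:(0,e]\to(0,1]$ such that
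$$(\varepsilon_i,\varphi(\varepsilon_i))_{i\le j}\in W_j\qquad\text{whenever }e\ge\varepsilon_1\ge\dots\ge\varepsilon_j>0.\tag{13}$$
This is clear for $j=0$. Assume it for some $j<p$, and put $\psi(\varepsilon)=\varphi(\varepsilon/2)$.

Fix $\varepsilon\in(0,e]$. Given $e\ge\varepsilon_1\ge\dots\ge\varepsilon_j\ge\varepsilon$, round each $\varepsilon_i$ down to the nearest number $\varepsilon_i'$ of the form $2^{-\nu}e$, $\nu\in\mathbb N$. The list $(\varepsilon_i',\varphi(\varepsilon_i'))_i$ belongs to $W_j$, and the list $(\varepsilon_i,\psi(\varepsilon_i))_i$ is weaker.

Only finitely many rounded lists occur for this $\varepsilon$. So there is a single $\eta>0$ such that appending $(\varepsilon,\eta)$ to any of the lists $(\varepsilon_i,\psi(\varepsilon_i))_i$ gives a list in $W_{j+1}$. This property of $(\varepsilon,\eta)$ is definable, so we may choose $\eta=\chi(\varepsilon)$ definably.

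The function $\min(\psi(\varepsilon),\chi(\varepsilon),\varepsilon)$ is positive, definable, and tends to $0$ with $\varepsilon$. It is therefore nondecreasing near $0$. After shrinking $e$, it satisfies (13) for $j+1$.

Take $e$ and $\varphi$ for $j=p$. The set $W_p$ is invariant under permutations. So any $p$ requirements of the form $(\varepsilon,\varphi(\varepsilon))$ can be met simultaneously on any $S$ with $\#S\le k$. Define
$$\omega_0(s)=\inf\big(\{e\}\cup\{\varepsilon\in(0,e]:\varphi(\varepsilon)\ge s\}\big),\qquad\omega(s)=s+\sup_{s'>0}\omega_0(s')\min(1,s/s').$$
The function $\omega_0$ is bounded and tends to $0$ as $s\to0$. So $\omega$ is a definable modulus, and $\omega>\omega_0$ on $(0,\infty)$.

Let $t\ge1/e$ and $S\subset B(0,t)$ with $\#S\le k$. Assign one requirement to each ordered pair $y\ne z$ in $S$, as follows. Put $s=|y-z|$.

- If $\omega(s)\le1/t$, there is $\varepsilon<\omega(s)$ with $\varphi(\varepsilon)\ge s$. The requirement $(\varepsilon,\varphi(\varepsilon))$ gives $\Delta(y,z)\le\omega(s)$.
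- If $\omega(s)>1/t$, the requirement $(1/t,\varphi(1/t))$ gives $\Delta(y,z)\le t\,\omega(s)/\varphi(1/t)$.

There are at most $p$ such requirements. The lemma follows with $M(t)=t/\varphi(1/t)$. ∎

**Proof of Theorem A.** Let $F$ be a $C^m$ section. Put $P^*=J_0F$ and replace $K_0$ by $\{P^*\}$. Apply Lemma 7.1 with $k$ from Theorem C.

For large $t$, let $K^t$ equal $K$ on $B(0,t)$ and $\mathcal P$ elsewhere. Every $S\subset\mathbb R^n$ with $\#S\le k$ carries a $CM(t)\omega$-field for $K^t$. Indeed, extend the field on $S\cap B(0,t)$ to a function, and take its jets on $S$.

Theorem C, with parameter $t$, gives a definable family $F_t$ such that $F_t$ is a section of $K$ on $B(0,t)$, $J_0F_t=P^*$, and $[F_t]\le CM(t)$.

Apply Proposition 3.1 to the family $(F_t-P^*)/M(t)$, with $d=1$, $\gamma=0$, $x_0=0$ and $r(t)=t/16$. The exceptional set is finite, and $M$ is $C^m$ for large $t$. So there is $t_*>0$ such that $(t,w)\mapsto F_t(w)$ is $C^m$ on $\{t>t_*,\ |w|<t/64\}$.

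Put
$$\tau(w)=t_*+64(1+|w|^2),\qquad G(w)=F_{\tau(w)}(w).$$
Then $G$ is definable and $C^m$ on $\mathbb R^n$. By Lemma 3.2, it is a section of $K$. ∎
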